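\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\cj}{\overline}

\begin{document}

\title[Delocalization for random Toeplitz matrices]
{Explicit formula for the resolvent of a random Toeplitz matrix and delocalization of its eigenvectors}
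\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $n\times n$ Toeplitz matrices with independent Gaussian diagonals, either real symmetric or complex Hermitian. Sen and Vir\'ag conjectured that every eigenvector of a random symmetric Toeplitz matrix is localized on $n^{o(1)}$ Fourier modes. We disprove this conjecture: for all but a vanishing fraction of the eigenvectors, every set of $n^{o(1)}$ modes carries a vanishing fraction of the mass. The commutator of the matrix with the shift has rank two. This yields an explicit formula linking the resolvent to a holomorphic $2\times2$ matrix on the unit disc. We prove that this matrix grows like a power of $n$ at most points of the circle, and deduce the delocalization.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Random Toeplitz matrices}
A basic question about a disordered system is whether its eigenvectors are \emph{localized}. In one dimension, with hopping amplitudes of size $r^{-\alpha}$ at distance $r$, strong disorder produces localization if $\alpha>1$ \cite{AM}. At the critical exponent $\alpha=1$, the heuristics of Anderson \cite{An} and Levitov \cite{Le} predict that localization fails, and the eigenvectors are expected to be multifractal \cite{MF}. A random Toeplitz matrix, written in the Fourier basis, has exactly this critical decay.

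We use the scalar product $(f,g)=\int f\bar g\,\frac{d\theta}{2\pi}$ on the circle $z=e^{i\theta}$. Let $\cP$ be the space of polynomials of degree less than $n$, and $P$ the orthogonal projector onto $\cP$. A \emph{symbol} is a real distribution $\sigma=\sum_{k\in\Z}\sigma_kz^k$. Its Toeplitz matrix is
\[
T=T_n=P\sigma P=(\sigma_{j-k})_{0\le j,k<n}.
\]
We take $(\sigma_k)_{k\ge0}$ independent, centered and Gaussian, with $\EE|\sigma_k|^2=1/n$ for $k\ge1$. There are two models.
\begin{itemize}
\item In the \emph{real model}, all $\sigma_k$ are real and $\EE\sigma_0^2=2/n$.
\item In the \emph{complex model}, $\sigma_k$ has a rotation invariant law for $k\ge1$, and $\EE\sigma_0^2=1/n$.
\end{itemize}
The value of $\sigma_0$ has no effect on the eigenvectors. With our choice, $\sqrt n\,\sigma$ is a white noise on the circle in the complex model. In the real model it is the same white noise on $(0,\pi)$, extended evenly.

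The eigenvalues $\lambda_j$ of $T$ are almost surely simple, since they are simple for the symbol $z+\bar z$. We denote by $\psi_j\in\cP$ the normalized eigenvectors. Their discrete Fourier transforms are the unit vectors
\[
\widehat\psi_j(a)=m^{-1/2}\psi_j(e^{2\pi ia/m}),\qquad a\in\Z/m\Z,
\]
where $m=n$ or $m=2n$.

Answering a question of Bai \cite{Bai}, Bryc, Dembo and Jiang \cite{BDJ} and Hammond and Miller \cite{HM} proved that the eigenvalues of random symmetric Toeplitz matrices have a limiting distribution. Sen and Vir\'ag showed that it has a bounded density \cite{SV1}, and found the asymptotics of the largest eigenvalue \cite{SV2}. In \cite{SV2} they made the following \emph{localization conjecture}, with $m=2n$: with high probability, each $\widehat\psi_j$ has a proportion $1-o(1)$ of its $\ell^2$ norm on a set of size $n^{o(1)}$.

\subsection{Main results}
We begin with a deterministic identity. Let $E\in\R$ lie outside the spectrum of $T$, and set
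\[
G=(T-E)^{-1}P,\qquad k_w(z)=\frac1{1-\bar wz},\qquad \beta_w=P(\sigma z^nk_w),\qquad w\in\D.
\]
For $v,w\in\D$ we define
\begin{equation}\label{Q}
Q(v,w)=(1-\bar wv)
\begin{pmatrix}
(Gk_w,k_v)&(G\beta_w,k_v)\\
(Gk_w,\beta_v)&(G\beta_w,\beta_v)-((\sigma-E)k_w,k_v)
\end{pmatrix}
-\begin{pmatrix}0&v^n\\ \bar w^n&0\end{pmatrix}.
\end{equation}
Since $(f,k_v)=f(v)$ for $f\in\cP$, the first row is a polynomial in $v$.

\begin{definition}
We denote by $V$ the real vector space of polynomials $p$ of degree at most $n$ such that $p=z^n\bar p$ on the circle and $(\sigma-E)p$ has no Fourier modes in $\{1,\dots,n-1\}$. For $p\in V$ we can write
\begin{equation}\label{split}
(\sigma-E)p=\cj{p^+}+z^np^+,
\end{equation}
where $p^+$ has only non-negative modes. We set $F_p=(p,p^+)^{\mathsf T}$. This is a holomorphic map from $\D$ to $\C^2$.
\end{definition}

\begin{theorem}[Explicit formula]\label{thm:formula}
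Let $\Omega=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and $J=-i\Omega$. For $p\in V$ and $v,w\in\D$,
\begin{equation}\label{formula}
F_p(v)=Q(v,w)\,\Omega\,\cj{F_p(w)}.
\end{equation}
The space $V$ has a basis $p_1,p_2$ such that the matrix $Y=(F_{p_1},F_{p_2})$ has constant determinant $i$. For any such basis,
\begin{equation}\label{factor}
Q(v,w)=Y(v)JY(w)^*.
\end{equation}
In particular, $\det Q=-1$ and $Y(v)Y(w)^{-1}=Q(v,w)Q(w,w)^{-1}$.
\end{theorem}

We regard $Y(v)Y(w)^{-1}$ as a transfer matrix, with hyperbolic distance in the role of length. The next result says that it has a positive Lyapunov exponent.

\begin{theorem}[Polynomial growth]\label{thm:growth}
Consider either model and fix $L>0$. Let $E$ and $\theta$ be uniform on $[-L,L]$ and on the circle, with $\sigma,E,\theta$ independent. Choose $p=p(\sigma,E)\in V$ measurably, with $\|F_p(0)\|=1$. For every $\eps>0$ there exists $c>0$ such that, for large $n$,
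\[
\PP\big(|p(e^{i\theta})|\ge n^c\big)\ge1-\eps.
\]
\end{theorem}

Our main result is the following consequence. Recall that $|\psi_j|^2\le n$ on the circle. A vector localized on $n^{o(1)}$ modes has its mass where $|\psi_j|^2=n^{1-o(1)}$.

\begin{theorem}[Delocalization]\label{thm:main}
In both models, for every $\eps>0$ there exists $c>0$ such that, for large $n$,
\[
\EE\,\frac1n\sum_{j=1}^n\int_{\{|\psi_j|^2>n^{1-c}\}}|\psi_j(e^{i\theta})|^2\,\frac{d\theta}{2\pi}\le\eps.
\]
\end{theorem}

\begin{corollary}[Failure of the localization conjecture]\label{cor}
In both models, for every $\eps>0$ there exists $c>0$ such that, for large $n$,
\[
\EE\,\frac1n\sum_{j=1}^n\ \max_{|A|\le n^c}\ \sum_{a\in A}|\widehat\psi_j(a)|^2\le\eps.
\]
In particular, the localization conjecture is false.
\end{corollary}

\begin{remark}
By Corollary \ref{cor}, the mean Shannon entropy of the probability vectors $|\widehat\psi_j|^2$ is at least $c\log n$. Thus the eigenvectors have positive information dimension. Bogomolny \cite{Bo} and Bogomolny and Giraud \cite{BG} predicted non-trivial fractal dimensions for these matrices on numerical and heuristic grounds, and related them to the low displacement rank. We know of no earlier rigorous delocalization result for Toeplitz eigenvectors in Fourier space.

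Our proof uses compactness and gives no value for $c$. We do not prove that the dimension is less than one. We treat only Gaussian entries, which is enough to refute the conjecture.
\end{remark}

The method is suggested by Pocovnicu's solution of the cubic Szeg\H{o} equation on the line \cite{Po}; see also G\'erard and Grellier \cite{GG}. In \cite{Po}, the commutator of the shift with the square of a Hankel operator has rank two. One operator is then a Cauchy-like matrix in the eigenbasis of the other, and the solution is a matrix element of a resolvent. These two features reappear in Lemma \ref{lem:cauchy} and in \eqref{formula}.

For Toeplitz matrices the underlying algebra is classical. Theorem \ref{thm:formula} is a form of the Christoffel--Darboux and Gohberg--Semencul identities \cite{GS,HR}, and $Y$ is a variant of the Riemann--Hilbert matrix of \cite{BDJo}. Our contribution is the analysis of $Y$ for a random symbol. The principle that irreducibility forces growth is due to Furstenberg \cite{Fu}. His theorem does not apply here, since our transfer matrices are not independent across scales.

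\subsection{Structure of the paper}
In Section 2 we prove Theorem \ref{thm:formula}. Averaging in $E$ then bounds the transfer matrices uniformly at all scales.

In Section 3 we count the negative eigenvalues of a corner of $G$. Their expected proportion stays away from $0$ and $1$.

In Section 4 we take scaling limits of $Y$ near the circle. If a limit is triangular, then at smaller scales $Q$ depends only on the nearby part of the symbol.

In Section 5 we exclude triangular limits. Locality would give many independent copies of $Q$ with a common null vector. This forces the sign of $Q_{11}$ to be deterministic, which contradicts Section 3.

In Section 6 we deduce Theorem \ref{thm:growth} from the strict subharmonicity of $\log\|F_p\|$. Spectral averaging then gives Theorem \ref{thm:main}.

\section{Explicit formula and a priori bounds}

In this section we prove Theorem \ref{thm:formula} and estimate $Q$ and $Y$.

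\begin{lemma}\label{lem:wronskian}
Let $V,\tilde V$ correspond to two symbols $\sigma,\tilde\sigma$, with the same $n$ and $E$. For $p\in V$ and $\tilde p\in\tilde V$, the function $W=p\tilde p^+-p^+\tilde p$ satisfies
\[
2\operatorname{Re}W=z^{-n}p\tilde p\,(\tilde\sigma-\sigma)
\]
in the sense of distributions on the circle.
\end{lemma}

\begin{proof}
We have $\cj W=z^{-n}\big(p\cj{\tilde p^+}-\cj{p^+}\tilde p\big)$. Add $W$ and use \eqref{split}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
For $p\in V$, set
\[
f=k_w\big(p-\cj{p(w)}z^n\big)=z^{n-1}\,\cj{\Big(\frac{p-p(w)}{z-w}\Big)}\in\cP.
\]
By \eqref{split},
\begin{equation}\label{sf}
(\sigma-E)f=k_w\cj{p^+}+z^nk_wp^+-\cj{p(w)}(\sigma-E)z^nk_w.
\end{equation}
The non-negative frequency part of $k_w\cj{p^+}$ is $\cj{p^+(w)}k_w$. Applying $P$, we get
\[
f=G\big(\cj{p^+(w)}\,k_w-\cj{p(w)}\,\beta_w\big).
\]
Evaluation at $v$ gives the first row of \eqref{formula}, for all $v\in\C$. Pairing \eqref{sf} with $z^nk_v$ gives
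\[
(f,\beta_v)=\frac{\bar w^n\cj{p^+(w)}+p^+(v)}{1-\bar wv}-\cj{p(w)}\,((\sigma-E)k_w,k_v),
\]
which is the second row.

The space $V$ is defined by $n-1$ real conditions in a real space of dimension $n+1$, so $\dim V\ge2$. Suppose that $F_p(w)+iF_q(w)=0$ with $p,q\in V$. Then \eqref{formula} gives $p=iq$, and the symmetry $p=z^n\bar p$ gives $p=q=0$. Hence $\dim V=2$ and $Y(w)$ is invertible for any basis.

By Lemma \ref{lem:wronskian}, $\det Y$ is an imaginary constant, which we normalize to be $i$. Finally, \eqref{factor} follows from \eqref{formula} and the identity $A^{\mathsf T}\Omega A=(\det A)\Omega$.
\end{proof}

From now on $I=[-L,L]$ is fixed. The variables $\sigma,E,\theta$ are independent, and $\theta$ is uniform. We allow $E$ to have any density on $I$ that is bounded uniformly in $n$. Constants may depend on $L$ and on this bound. We write $\rho$ for the hyperbolic distance and $\D_n=\{|w|\le e^{-1/n}\}$.

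Boole's identity (see \cite{AW}) states that, for $f\in\cP$, the set $\{E\in\R:|(Gf,f)|>t\}$ has measure $2\|f\|^2/t$. By polarization, if $f,g$ do not depend on $E$, then
\begin{equation}\label{boole}
\PP\big(|(Gf,g)|>t\big)\le Ct^{-1}\,\EE\|f\|\|g\|.
\end{equation}

\begin{lemma}\label{lem:bounds}
In both models, for $v,w\in\D$,
\begin{equation}\label{upper}
\PP\big(\|Q(v,w)\|>t\Lambda\big)\le\frac Ct,
\qquad\text{where }\ \Lambda=\frac{|1-\bar wv|+1/n}{\sqrt{(1-|v|)(1-|w|)}}.
\end{equation}
Moreover, for $w\in\D_n$,
\begin{gather}
\EE\sup_{\rho(v,w)\le R}\|Y(v)Y(w)^{-1}\|^{1/4}\le C_R,\label{transfer}\\
\PP\big(|Q_{jj}(w,w)|<t\big)\le Ct,\qquad j=1,2.\label{lower}
\end{gather}
\end{lemma}

\begin{proof}
We have $\|k_w\|^2=\EE\|\beta_w\|^2=(1-|w|^2)^{-1}$ and $\Lambda\ge1$. The term
\[
(1-\bar wv)(\sigma k_w,k_v)=\sigma_0+\sum_{k\ge1}(\sigma_kv^k+\sigma_{-k}\bar w^k)
\]
has $L^2(\PP)$ norm at most $C\Lambda$. So \eqref{upper} follows from \eqref{boole}.

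If $w\in\D_n$ and $\rho(v,w)\le R+1$, then $\Lambda\le C_R$. The function $\|Q(\cdot,w)\|^{1/2}$ is subharmonic, so its supremum over $\rho(v,w)\le R$ has bounded expectation. Since $\|Q(w,w)^{-1}\|=\|Q(w,w)\|$, the Cauchy--Schwarz inequality gives \eqref{transfer}.

As a function $h(E)$, the entry $Q_{jj}(w,w)$ is rational, real on $\R$, and maps the upper half-plane $\C_+$ to itself. Hence
\[
\int_\R\frac{t}{h(E)^2+t^2}\,\frac{dE}{\pi(1+E^2)}
=\operatorname{Im}\frac{-1}{h(i)+it}\le\frac1{\operatorname{Im}h(i)}.
\]
For $j=2$ we have $\operatorname{Im}h(i)\ge1$. For $j=1$, Jensen's inequality gives $\operatorname{Im}h(i)\ge(1-e^{-2})/(1+\|Tf\|^2)$, where $f=Pk_w/\|Pk_w\|$. As $\EE\|Tf\|^2\le2$, we obtain \eqref{lower}.
\end{proof}

\section{Negative eigenvalues of a corner of the resolvent}

This section concerns the complex model only. We write $\nu(A)$ for the number of negative eigenvalues of a Hermitian matrix $A$, and set $\cN_n(x)=\frac1n\EE\,\nu(T_n-x)$. The next proof uses the circulant representation of \cite{SV1} and a dilation argument in the manner of \cite{Kl}.

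\begin{lemma}\label{lem:ids}
There is a symmetric probability distribution with unbounded support whose distribution function $\cN$ satisfies
\[
\int_{-K}^K|\cN_n-\cN|\le C_Kn^{-1/3}\qquad\text{for all }K>0.
\]
Moreover, $\cN$ is locally Lipschitz on $\R\setminus\{0\}$, and $|x|\cN'(x)\le1/2$.
\end{lemma}

\begin{proof}
On $\Z/2n\Z$, let $U$ be the cyclic shift and $D=\operatorname{diag}(\sqrt2\,g_a)$, where the $g_a$ are independent standard real Gaussians. In the Fourier basis, $D$ is a circulant matrix whose $n\times n$ corner has the law of $T_n$. So $T_n\oplus0$ is unitarily equivalent in law to $\chi(U)D\chi(U)$, where $\chi$ is the indicator of a half circle.

Let $\chi_R$ be the Fej\'er mean of $\chi$ of degree $R\le n$. Then $0\le\chi_R\le1$ and $\|\chi(U)-\chi_R(U)\|_{HS}^2\le Cn/R$. For deterministic $A,B$ we have $\EE\|ADB\|_{HS}^2\le2\|A\|_{HS}^2\|B\|^2$. By the Hoffman--Wielandt inequality, replacing $\chi$ by $\chi_R$ changes the mean distribution function of the eigenvalues by $O(R^{-1/2})$ in $L^1$.

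Let $n'\ge n$. The band matrix $\chi_R(U)D\chi_R(U)$ on $\Z/2nn'\Z$ differs from a direct sum of $n'$ copies of the one on $\Z/2n\Z$ by a matrix of rank $O(Rn')$. Their mean distribution functions therefore differ by $O(R/n)$. The same argument applies with $n$ and $n'$ exchanged, so
\[
\int_{-K}^K|\cN_n-\cN_{n'}|\le C_K(R^{-1/2}+R/n).
\]
We take $R=\lfloor n^{2/3}\rfloor$ and let $n'\to\infty$.

Since $T_n$ is a compression of $D$, every moment of $d\cN_n$ is bounded in $n$. So $d\cN$ is a symmetric probability measure and the moments converge. In the discrete Fourier basis of $\cP$, the diagonal entries of $T_n$ are centered Gaussians of variance at least $2/3$. By Jensen's inequality, the moment of order $2k$ of $d\cN$ is at least $(2/3)^k(2k-1)!!$. Hence the support is unbounded.

Finally, differentiate $\EE\,\nu(sT_n-x)$ at $s=1$, putting the derivative on the Gaussian density. This gives
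\[
-nx\,\cN_n'(x)=\sum_a\EE\big[(g_a^2-1)\,\nu(T_n-x)\big].
\]
Each $g_a$ multiplies a non-negative matrix of rank one. So $\nu(T_n-x)$, as a function of $g_a$, has at most one jump, and the jump has size one. For all $t$,
\[
\big|\EE(g_a^2-1)1_{g_a<t}\big|=(2\pi)^{-1/2}|t|e^{-t^2/2}\le1/4.
\]
There are $2n$ terms, so $|x|\cN_n'(x)\le1/2$. This bound passes to the limit.
\end{proof}

\begin{proposition}\label{prop:count}
Let $N/n\to0$ and $N/n^{2/3}\to\infty$. Let $M$ be the compression of $G$ to the polynomials of degree less than $N$. There exist $c>0$ and $\xi:I\to[c,1-c]$ such that
\[
N^{-1}\,\EE[\nu(M)\mid E]\to\xi(E)\qquad\text{in }L^1(I).
\]
\end{proposition}

\begin{proof}
The matrix $M^{-1}$ is the Schur complement of the lower block of size $n-N$ in $T-E$. By additivity of inertia,
\[
\EE[\nu(M)\mid E]=n\,\cN_n(E)-(n-N)\,\cN_{n-N}\Big(E\sqrt{\tfrac n{n-N}}\Big).
\]
By Lemma \ref{lem:ids}, we may replace $\cN_n$ and $\cN_{n-N}$ by $\cN$, with an error $O(n^{2/3})$ in $L^1(I)$. Dominated convergence gives the limit $\xi(E)=\cN(E)-\frac E2\cN'(E)$. For $0<E\le L$ we have $1/4\le\xi(E)\le\cN(L)<1$, and $\xi(-E)=1-\xi(E)$.
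\end{proof}

\section{Scaling limits near the circle}

We now magnify a small neighborhood of $e^{i\theta}$. A \emph{scale} is a sequence $\delta=\delta_n$, defined for infinitely many $n$, such that $n\delta\to\infty$ and $n^{2/3}\delta\to0$. For $s,s'\in\C_+$ we set
\[
v(s)=e^{i(\theta+\delta s)},\quad Y_n(s)=Y(v(s)),\quad Q_n(s,s')=Q(v(s),v(s')),\quad Q_n(s)=Q_n(s,s).
\]
The matrix $Y$ is defined up to right multiplication by $SL_2(\R)$, and we choose it so that
\[
\|Y_n(i)\|^2=\|Q_n(i)\|.
\]
To see that this is possible, diagonalize $Q_n(i)$ and $J$. This gives a matrix $Y_0$ of the required norm with $Y_0JY_0^*=Q_n(i)$ and $\det Y_0=i$. Then $g=Y_n(i)^{-1}Y_0$ satisfies $g\Omega g^*=\Omega=g\Omega g^{\mathsf T}$, so it is real.

By Lemma \ref{lem:bounds}, $Y_n$ is tight for locally uniform convergence on $\C_+$. Any subsequential limit in law $\sY$ is called a \emph{scaling limit}. We set $\sQ(s,s')=\sY(s)J\sY(s')^*$ and $\sQ(s)=\sQ(s,s)$. By \eqref{transfer} and \eqref{lower},
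\begin{equation}\label{limit}
\EE\sup_{\rho(s',s)\le R}\|\sY(s')\sY(s)^{-1}\|^{1/4}\le C_R,
\qquad \sQ_{11}(i)\,\sQ_{22}(i)\ne0\ \text{ a.s.}
\end{equation}
Since $\theta$ is uniform, the law of $\sQ$ is invariant under real translations. The same is true for $\sY$ modulo $SL_2(\R)$, which is determined by $\sQ$.

\begin{definition}
We say that $\sY$ is \emph{reducible} if there are unit vectors $r\in\R^2$ and $\zeta\in\C^2$ such that $\zeta^*\sY(s)r=0$ for all $s$. We denote this event by $\cA$.
\end{definition}

On $\cA$, the row $\zeta^*\sY(s)$ is a complex multiple of a real row. Therefore
\begin{equation}\label{null}
\zeta^*\sQ(s)\zeta=0\qquad\text{for all }s\in\C_+.
\end{equation}

\begin{lemma}\label{lem:slow}
For $a\in\R$ and $s\in\C_+$, we have $1_{\cA}\log\|\sY(a+2^{-m}s)\|=o(m)$ in probability as $m\to\infty$.
\end{lemma}

\begin{proof}
On $\cA$ we can write
\[
\sY(s)=U\begin{pmatrix}f(s)&g(s)\\0&1/f(s)\end{pmatrix}O,
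\]
with constant unitary matrices $U,O$. Set $u=\log|f/f(i)|$ on $\cA$, and $u=0$ elsewhere. This function is harmonic, and $|u(s')-u(s)|\le\log\|\sY(s')\sY(s)^{-1}\|$. By \eqref{limit},
\[
\EE|\nabla u(x+iy)|^2\le Cy^{-2}.
\]
In particular, $\EE\,u(x+iy)^2\le C\log^2(2/y)$ for $|x|\le2$ and $y\le1$.

Take a non-negative $\phi\in C_c^\infty(-2,2)$ equal to $1$ on $[0,1]$, and let
\[
\Psi(y)=\int\phi(x)\,\EE\,u(x+iy)^2\,dx.
\]
The identity $\partial_y^2u^2=2|\nabla u|^2-\partial_x^2u^2$ gives $|\Psi''(y)|\le Cy^{-2}$. Hence $\Psi(y)\le C\log(2/y)$ for $y\le1$.

Let $x$ be independent and uniform on $[0,1]$. Set
\[
s_j=x+i2^{-j},\qquad X_j=\log\|\sY(s_{j+1})\sY(s_j)^{-1}\|,\qquad b=\lceil\sqrt m\,\rceil.
\]
For $j\le m$, both $u(s_j)$ and $X_j+\dots+X_{j+b}$ have second moment $O(m)$. Apply Chebyshev's inequality at the $O(\sqrt m)$ multiples of $b$. This gives
\[
\max_{j\le m}\big(|u(s_j)|+X_j\big)=o(m)\qquad\text{in probability.}
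\]
The upper right entry of the transfer matrix shows that
\[
\Big|\frac gf(s_{j+1})-\frac gf(s_j)\Big|\le\frac{e^{X_j}}{|f(s_j)f(s_{j+1})|}.
\]
Summing in $j$, we obtain $1_{\cA}\log\|\sY(s_m)\sY(s_0)^{-1}\|=o(m)$. By translation invariance, the law of this quantity does not depend on $x$, so the estimate also holds for $x=a$. We conclude with \eqref{limit}.
\end{proof}

\begin{lemma}[Locality]\label{lem:local}
Let $\tilde\sigma$ be a second symbol, following the complex model and independent of $(E,\theta)$. Suppose that $\tilde\sigma=\sigma$ on the arc $\theta+\delta(a-1,a+1)$ with probability tending to one. Let $(\sY,\tilde\sY)$ be a joint scaling limit. Then $\Gamma=\sY^{-1}\tilde\sY$ extends holomorphically across $(a-1,a+1)$, with values in $SL_2(\R)$ on this interval. Moreover, for $s\in\C_+$,
\[
1_{\cA}\,\big\|\tilde\sQ(a+2^{-m}s)-\sQ(a+2^{-m}s)\big\|\to0\qquad\text{in probability.}
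\]
\end{lemma}

\begin{proof}
The entries of $\Gamma_n=Y_n^{-1}\tilde Y_n$ have the form $\pm W/i$, with $W$ as in Lemma \ref{lem:wronskian}. If the symbols agree on the arc, their imaginary parts vanish there. Then $\Gamma_n$ extends by reflection to the disc $|s-a|<1$.

In the upper half of this disc, write $Y_n(s)=Q_n(s,i)\Omega\cj{Y_n(i)}$ and apply \eqref{upper}, where now $\Lambda\le C(\operatorname{Im}s)^{-1/2}$. The same applies to $\tilde Y_n$, so
\[
\EE\log\|\Gamma_n(s)\|\le C\log(2/\operatorname{Im}s).
\]
The right side is integrable on the half disc. Since $\log\|\Gamma_n\|$ is non-negative and subharmonic, the extensions are tight on the full disc. This proves the first claim.

Since $\Gamma(a)\in SL_2(\R)$, we have $\Gamma J\Gamma^*-J=O(2^{-m})$ at the point $a+2^{-m}s$. The second claim follows from Lemma \ref{lem:slow} and the identity $\tilde\sQ-\sQ=\sY(\Gamma J\Gamma^*-J)\sY^*$.
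\end{proof}

\section{Irreducibility of the scaling limits}

The purpose of this section is to prove the following statement.

\begin{proposition}\label{prop:irr}
In both models, every scaling limit satisfies $\PP(\cA)=0$.
\end{proposition}

We use the following \emph{resampling} construction. Choose $m_n\to\infty$ with $m_n\delta\to0$. With probability tending to one, the arcs
\[
\theta+\delta(2j-1,2j+1),\qquad 1\le j\le m_n,
\]
all lie in $(0,\pi)$ or all lie in $(-\pi,0)$. In that case, let $\sigma^{(j)}$ equal $\sigma$ on the $j$-th arc and equal a fresh copy of the complex model elsewhere. In the other case, and for $j>m_n$, let $\sigma^{(j)}$ be entirely fresh. Given $(E,\theta)$, the $\sigma^{(j)}$ are independent and follow the complex model.

\begin{lemma}\label{lem:constant}
Suppose that $\PP(\cA)>0$ for some scaling limit. Then there exist a scale $\delta'$ and sets $I_n\subset I$ with $\inf|I_n|>0$ such that, for $E$ uniform on $I_n$, every scaling limit of the complex model at scale $\delta'$ is almost surely constant in $s$.
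\end{lemma}

\begin{proof}
Multiplying $\delta$ by $1+o(1)$, we may assume that $n\delta\in2\pi\Z$. We resample, and pass to a joint scaling limit for $\sigma,\sigma^{(1)},\sigma^{(2)},\dots$. Let $(s_l)$ be dense in $\C_+$.

By \eqref{null}, Lemma \ref{lem:local} and a diagonal argument, we can choose $\eta_n\to0$ so slowly that $\delta'=\eta_n\delta$ is a scale and the fields
\[
q_n^{(j)}(s)=Q_n^{(j)}(2j+\eta_ns)
\]
satisfy, for every $m$,
\begin{equation}\label{common}
\liminf_n\ \PP\Big(\min_{\|\zeta\|=1}\ \max_{j,l\le m}|\zeta^*q_n^{(j)}(s_l)\zeta|\le\frac1m\Big)\ge\PP(\cA).
\end{equation}

Let $\mathcal R_t=\operatorname{diag}(1,e^{it})$. Replacing $\sigma(z)$ by $\sigma(e^{i\alpha}z)$ preserves the complex model. It replaces $Q(v,w)$ by
\begin{equation}\label{rotation}
\mathcal R_{n\alpha}\,Q(e^{i\alpha}v,e^{i\alpha}w)\,\mathcal R_{n\alpha}^*.
\end{equation}
Thus, given $(E,\theta)$, the fields $q_n^{(j)}$ are independent with a common law $\mu_n$. This is the conditional law of $Q_n(\cdot)$ in the complex model at scale $\delta'$.

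The random measures $\mu_n$ are tight, because their means are. Let $\mu$ be a limit in law. The fields then converge jointly to a sequence $q^{(j)}$ which, given $\mu$, is independent with law $\mu$. Apply \eqref{rotation} with $\alpha=t/n$. Since $\alpha/\delta'\to0$, the measure $\mu$ is almost surely invariant under conjugation by every $\mathcal R_t$.

By \eqref{common}, with probability at least $\PP(\cA)$ there is a unit vector $\zeta$ such that $\zeta^*q^{(j)}(s)\zeta=0$ for all $j,s$. We work on this event. The $q^{(j)}$ are dense in the support of $\mu$. By rotation invariance, every field $q$ in the support satisfies
\[
(\mathcal R_t\zeta)^*q(s)(\mathcal R_t\zeta)=0\qquad\text{for all }t,s.
\]
The second part of \eqref{limit} shows that $\zeta_1\zeta_2\ne0$. Hence $q_{12}=0$ and $|\zeta_1|^2q_{11}+|\zeta_2|^2q_{22}=0$. As $\det q=-1$, we get $q_{11}^2=|\zeta_2/\zeta_1|^2$. By continuity, $q$ is constant in $s$.

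Set $\Phi(q)=\sum_l2^{-l}\min(1,\|q(s_l)-q(i)\|)$. We have proved that $\int\Phi\,d\mu=0$ with positive probability. By \eqref{rotation}, $\int\Phi\,d\mu_n$ depends only on $E$. It therefore tends to zero uniformly on some sets $I_n$ whose measures are bounded below.
\end{proof}

Next we look at the corner $M$ of Proposition \ref{prop:count} in the orthonormal basis
\[
\phi_a=N^{-1/2}\sum_{j<N}\bar\omega_a^{\,j}z^j,\qquad\omega_a=e^{i(\theta+2\pi a/N)},\qquad0\le a<N.
\]
We write $M_{ab}=(G\phi_b,\phi_a)$. The approximation below is the one used in the fast multipole method \cite{GR}.

\begin{lemma}\label{lem:cauchy}
Let $K\ge2$ be a power of two. Let $M_0$ be the block diagonal part of $(M_{ab})$, with consecutive blocks of size $K$. Then $M=M_0+M_1+M_2$, where $M_1,M_2$ are Hermitian and
\[
\EE\operatorname{rank}M_1\le CNK^{-1/3},\qquad\|M_2\|\le2K^{-2}.
\]
\end{lemma}

\begin{proof}
Let $S=PzP$ be the shift on $\cP$. The commutator $[T,S]$ is supported on one row and one column, so $[G,S]$ has rank at most two.

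Let $\tilde S$ be the shift on polynomials of degree less than $N$, completed by $\tilde Sz^{N-1}=e^{iN\theta}$. It is unitary, and $\tilde S\phi_a=\omega_a\phi_a$. The compression adds at most one to the rank of the commutator, and the completion adds at most two. Hence
\begin{equation}\label{five}
\operatorname{rank}\big((\omega_b-\omega_a)M_{ab}\big)_{a,b}=\operatorname{rank}[M,\tilde S]\le5.
\end{equation}

The part of $M-M_0$ above the diagonal splits into blocks $A\times B$. Here $A,B$ are the two halves of a dyadic interval of length $2m$, truncated at $N$, with $K\le m<N$. For each $m$ there are at most $N/m$ blocks, and they involve disjoint indices.

Fix a block. By \eqref{boole}, all its entries are at most $m^3$ in modulus with probability $1-O(1/m)$. If this fails, we put the whole block in $M_1$, at an expected cost $O(1)$ in rank.

Otherwise, we put the first and last $\lceil m^{2/3}\rceil$ rows in $M_1$. We divide the other rows into $O(m^{1/3})$ groups of diameter at most $m^{2/3}/10$. Fix $a_0$ in a group. For $a$ in that group and $b\in B$, the ratio
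\[
x_{ab}=\frac{\omega_a-\omega_{a_0}}{\omega_b-\omega_{a_0}}
\]
has modulus at most $1/2$. With $\ell=6\log_2m$, we have
\[
M_{ab}(1-x_{ab}^\ell)=(\omega_b-\omega_a)M_{ab}\sum_{k<\ell}\frac{(\omega_a-\omega_{a_0})^k}{(\omega_b-\omega_{a_0})^{k+1}}.
\]
By \eqref{five}, this matrix has rank at most $5\ell$, and we put it in $M_1$. The remaining entries are at most $m^{-3}$, and we put them in $M_2$.

Each block thus contributes $O(m^{2/3})$ to the expected rank of $M_1$. After adding the adjoint blocks, each value of $m$ contributes at most $m^{-2}$ to $\|M_2\|$. It remains to sum over dyadic $m\ge K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:irr}]
Suppose that $\PP(\cA)>0$. We pass to the complex model, with the scale and the law of $E$ given by Lemma \ref{lem:constant}, and we rename this scale $\delta$. Set
\[
h=Q_n(i)_{11},\qquad\pi_n(E)=\PP(h<0\mid E).
\]
By \eqref{rotation}, conditioning also on $\theta$ does not change $\pi_n$.

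\emph{Step 1: the sign of $h$ is asymptotically deterministic.} We resample at the scale $\delta$. In any joint limit, $\sY,\sY^{(1)},\sY^{(2)}$ are constant. By Lemma \ref{lem:local}, the constant matrices $\sY^{-1}\sY^{(j)}$ are real. So $\sQ^{(1)}=\sQ=\sQ^{(2)}$, and $\sQ_{11}\ne0$. Thus two conditionally independent copies of $h$ have the same sign with probability tending to one. In other words,
\begin{equation}\label{sign}
\EE\big[\pi_n(1-\pi_n)\big]\to0.
\end{equation}

\emph{Step 2: the diagonal blocks of $M$ are nearly scalar.} Take $N=\lfloor1/\delta\rfloor$. We claim that for fixed $a,b$,
\begin{equation}\label{scalar}
((G-h)\phi_b,\phi_a)\to0\qquad\text{in probability.}
\end{equation}
Consider the vectors
\[
f_s=\sqrt\delta\,Pk_{v(s)}=\sqrt\delta\sum_{j<n}e^{-i\bar sj\delta}e^{-ij\theta}z^j.
\]
By \eqref{Q} and $n\delta\to\infty$,
\[
((G-h)f_{s'},f_s)=\frac{\delta}{1-\cj{v(s')}v(s)}\Big(Q_n(s,s')_{11}-h\,(1+o(1))\Big).
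\]
This tends to zero in probability, since all scaling limits are constant.

The functions $t\mapsto e^{-i\bar st}$, $s\in\C_+$, span a dense subspace of $L^2(\R_+)$. We use them to approximate $e^{-2\pi iat}1_{[0,1]}(t)$ and take Riemann sums. For any $\eta>0$ and large $n$, the vector $\phi_a$ is then within $\eta$ of a fixed finite linear combination of the $f_s$. By \eqref{boole} and the tightness of $h$, the resulting error in \eqref{scalar} tends to zero in probability with $\eta$, uniformly in $n$. This proves the claim.

\emph{Step 3: counting.} Fix $K$ and apply Lemma \ref{lem:cauchy}. Each complete block $B$ of $M_0$ is obtained from the first by a shift of $\theta$. By \eqref{scalar}, it equals $h_B\,\mathrm{Id}+o(1)$ in probability, uniformly in $B$. Here $h_B$ has the same conditional law as $h$. By \eqref{lower}, $\PP(|h_B|\le3K^{-2})\le CK^{-2}$. Weyl's inequalities now give
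\[
\EE\,\big|\nu(M)-K\,\#\{B:h_B<0\}\big|\le\big(CK^{-1/3}+o(1)\big)N.
\]
We condition on $E$, let $n\to\infty$, and then let $K\to\infty$. By Proposition \ref{prop:count}, we obtain $\EE|\pi_n-\xi|\to0$. Since $c\le\xi\le1-c$, this contradicts \eqref{sign}.
\end{proof}

\section{Polynomial growth and delocalization of the eigenvectors}

We now prove the remaining results, for both models at once. From here on, $E$ is uniform on $I$. Let $p$ be as in Theorem \ref{thm:growth}, and set $u=\log\|F_p\|$. This function is smooth in $\D$, with
\[
u(0)=0,\qquad\Delta u=\frac{2|\det(F_p,F_p')|^2}{\|F_p\|^4}\ge0.
\]

\begin{lemma}\label{lem:strict}
For every $\eta>0$ there exists $\tau>0$ such that, for large $n$ and all $\delta\in[n^{-9/10},n^{-4/5}]$,
\[
\PP\big(\delta^2\Delta u(e^{i\theta-\delta})<\tau\big)\le\eta.
\]
\end{lemma}

\begin{proof}
Otherwise the inequality fails along some scale $\delta_n$, with $\tau_n\to0$. Up to a positive factor, $F_p(v(s))=Y_n(s)r_n$ for a real unit vector $r_n$. Let $(\sY,r)$ be a joint limit, and set $w(s)=\det(\sY(s)r,\sY'(s)r)$. Then $\PP(w(i)=0)\ge\eta$.

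Since $p$ does not depend on $\theta$, the same bound holds at $x+i$ for every real $x$. By Fubini's theorem, with positive probability $w(x+i)=0$ for a set of $x$ of positive measure. Then $w\equiv0$, so $\sY(s)r$ has constant direction. This contradicts Proposition \ref{prop:irr}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Let $Z_t$ be an independent planar Brownian motion, started uniformly on $|v|=1/2$. Let $t_n$ be its exit time from $\D_n$. The exit point is uniform on $\partial\D_n$, and the mean occupation density is at most $C(1-|v|)$. By It\^o's formula,
\begin{equation}\label{ito}
u(Z_{t_n})=u(Z_0)+\int_0^{t_n}\nabla u(Z_t)\cdot dZ_t+\frac12\int_0^{t_n}\Delta u(Z_t)\,dt.
\end{equation}

By \eqref{transfer}, the oscillation of $u$ on a hyperbolic ball of fixed radius centered in $\D_n$ has bounded second moment. So $u(Z_0)$ is tight. By Caccioppoli's inequality for subharmonic functions, $\EE\int|\nabla u|^2\le C$ on each such ball. Covering $\D_n$ by these balls, we see that the stochastic integral has variance $O(\log n)$.

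Write $\delta(t)=-\log|Z_t|$, and let
\[
H=\int_0^{t_n}1_{\{n^{-9/10}\le\delta(t)\le n^{-4/5}\}}\,\frac{dt}{\delta(t)^2}.
\]
The path crosses at least $c\log n$ dyadic annuli in this range. By scaling and the strong Markov property, each crossing contributes a fixed positive amount to $H$, with conditional probability bounded below. Hence $H\ge c_0\log n$ with probability tending to one.

By Lemma \ref{lem:strict}, the times at which $\delta(t)^2\Delta u(Z_t)<\tau$ contribute at most $C\eta\log n$ to $\EE H$. So the last term of \eqref{ito} is at least $\frac14c_0\tau\log n$, with probability at least $1-C\eta-o(1)$. For $w=e^{i\theta-1/n}$, this gives
\begin{equation}\label{inside}
\PP\big(\|F_p(w)\|\ge n^{c_0\tau/5}\big)\ge1-C\eta-o(1).
\end{equation}

It remains to reach the circle. Consider the entire functions
\[
g_n(s)=p(e^{i(\theta+s/n)})/\|F_p(w)\|.
\]
If $v=e^{i(\theta+s/n)}$ with $s$ bounded, then $|1-\bar wv|\le C/n$, and evaluation at $v$ has norm at most $C\sqrt n$ on $\cP$. The first row of \eqref{formula} and \eqref{boole} therefore give $\EE|g_n(s)|^{1/2}\le C$, locally uniformly in $s$. So $g_n$ is tight.

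Taking $v=w$ in the same row, we get
\[
|g_n(i)|\ge\frac{|Q_{11}(w,w)|}{1+2\|Q(w,w)\|}.
\]
By \eqref{upper} and \eqref{lower}, every limit of $g_n$ is almost surely a non-zero entire function. Hence $1/|g_n(x)|$ is tight when $x$ is independent and uniform on $[0,1]$. Since $\theta+x/n$ is uniform and independent of $(\sigma,E)$, the theorem follows from \eqref{inside}.
\end{proof}

We recall the spectral averaging inequality \cite{SW}. Let $A$ be Hermitian, let $\kappa\ge1$, and let $\mu_\gamma$ be the spectral measure of $A+\kappa\gamma(\cdot,e)e$ at the vector $e$. Then, for every Borel set $B$,
\begin{equation}\label{averaging}
\int_\R\mu_\gamma(B)\,d\gamma\le|B|.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\EE\frac1n\operatorname{tr}T^2\le2$, the eigenvalues outside $I$ contribute at most $2/L^2$ to the quantity in the theorem.

In the complex model, let $\mathcal H=\cP$. In the real model, $T$ commutes with the reflection $f\mapsto z^{n-1}f(1/z)$. We then let $\mathcal H$ be either of its two eigenspaces, and treat them in turn. Let $\Pi$ be the projector onto $\mathcal H$, and set
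\[
v=e^{i\theta},\qquad e=\Pi\Big(n^{-1/2}\sum_{j<n}\bar v^jz^j\Big).
\]
Then $f(v)=\sqrt n\,(f,e)$ for $f\in\mathcal H$. If $(f,e)\ne0$, we define
\[
\Theta(f,b)=\sqrt n\,\frac{\big(|(f,1)|^2+|(f,b)|^2\big)^{1/2}}{|(f,e)|}.
\]

\emph{Step 1: $\Theta(Ge,\beta_0)$ is large.} We have
\[
\Theta(Ge,\beta_0)=\frac{\big\|\big((\Pi G1)(v),(\Pi G\beta_0)(v)\big)\big\|}{|(Ge,e)|}.
\]
The denominator is tight by \eqref{boole}. Let $X=((G1)(v),(G\beta_0)(v)-v^n)$ be the first row of $Q(v,0)$. By \eqref{formula}, $\|X\|\ge|p(v)|$. In the complex model, the numerator is at least $\|X\|-1$.

In the real model, $G1$ and $G\beta_0$ have real coefficients. So the numerator is at least $\frac12\|X\pm v^{n-1}\bar X\|-1$. From $(p_1(v),p_2(v))=X\Omega\cj{Y(0)}$ and $p_j(v)=v^n\cj{p_j(v)}$, we obtain
\[
v^n\bar X=X\Sigma,\qquad\Sigma=(\Omega Q(0,0))^{-1}.
\]
The matrix $Q(0,0)$ is real symmetric with determinant $-1$, so $\Sigma^2=\mathrm{Id}$. Multiplying $X(\mathrm{Id}\pm\bar v\Sigma)$ by $\mathrm{Id}\mp\bar v\Sigma$ gives
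\[
\|X\pm v^{n-1}\bar X\|\ge\frac{|1-v^2|}{1+\|Q(0,0)\|}\,\|X\|.
\]
The reciprocal of the fraction is tight. Thus, in both models, Theorem \ref{thm:growth} shows that for every $\eta>0$ there is $c>0$ such that, for large $n$,
\begin{equation}\label{theta}
\PP\big(\Theta(Ge,\beta_0)<3n^c\big)\le\eta.
\end{equation}

\emph{Step 2: from the resolvent to the eigenvectors.} Fix $\theta$. Let $h$ be the symbol with $h_k=0$ for $|k|>n$ and, for $|k|\le n$,
\[
h_k=\frac{e^{-ik\theta}}n\ \text{ (complex model)},\qquad h_k=\frac{2\cos k\theta}n\ \text{ (real model)}.
\]
Its Cameron--Martin norm is bounded above and below. So we can write $\sigma=\sigma'+\gamma h$, where $\gamma$ is a centered Gaussian independent of $\sigma'$, with variance in $[C^{-1},C]$. Let $T'$ and $\beta_0'$ correspond to $\sigma'$. On $\mathcal H$ we have
\[
T=T'+\kappa\gamma(\cdot,e)e,
\]
with $\kappa=1$ in the complex model and $\kappa=2$ in the real model. Also, $\sqrt n\,|(f,P(hz^n))|\le2|(f,e)|$ for $f\in\mathcal H$. Hence
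\begin{equation}\label{compare}
|\Theta(f,\beta_0)-\Theta(f,\beta_0')|\le2|\gamma|.
\end{equation}

Set $\Theta'(E)=\Theta((T'-E)^{-1}e,\beta_0')$, and give it the value $0$ at the finitely many points where it is undefined. This function does not depend on $\gamma$. Since $Ge$ is proportional to $(T'-E)^{-1}e$, equations \eqref{theta} and \eqref{compare} give $\PP(\Theta'(E)<2n^c)\le2\eta$ for large $n$. The density of $\gamma$ is bounded, so \eqref{averaging} yields
\begin{equation}\label{palm}
\EE\,\frac1n\sum_{\psi_j\in\mathcal H,\ \lambda_j\in I}|\psi_j(v)|^2\,1_{\{\Theta'(\lambda_j)<2n^c\}}\le CL\eta.
\end{equation}
Here the expectation includes the average in $\theta$, and $C$ is an absolute constant.

\emph{Step 3: conclusion.} Suppose that $\psi_j\in\mathcal H$, $\psi_j(v)\ne0$, $\Theta'(\lambda_j)\ge2n^c$ and $2|\gamma|\le n^c$. Then $\psi_j$ is proportional to $(T'-\lambda_j)^{-1}e$, and \eqref{compare} gives $\Theta(\psi_j,\beta_0)\ge n^c$. This means that
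\[
|\psi_j(v)|^2\le n^{1-2c}B_j,\qquad\text{where }\ B_j=n\big(|(\psi_j,1)|^2+|(\psi_j,\beta_0)|^2\big).
\]
In particular, $|\psi_j(v)|^2\le n^{1-c}$ unless $B_j>n^c$.

The numbers $B_j$ do not depend on $\theta$, and Parseval's identity gives $\EE\frac1n\sum_jB_j=2$. So the indices with $B_j>n^c$ contribute at most $2n^{-c}$. The event $2|\gamma|>n^c$ contributes at most its probability, because $\frac1n\sum_j|\psi_j(v)|^2=1$. Together with \eqref{palm}, this bounds the quantity in the theorem by
\[
2L^{-2}+CL\eta+o(1).
\]
We choose first $L$ large and then $\eta$ small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A polynomial $\psi\in\cP$ is reproduced by the de la Vall\'ee Poussin kernel. By the Cauchy--Schwarz inequality,
\[
|\psi(e^{i\alpha})|^2\le C\int\frac{n\,|\psi(e^{i\theta})|^2}{1+n^2|e^{i\theta}-e^{i\alpha}|^2}\,d\theta.
\]
We sum over $\alpha=2\pi a/m$ with $a\in A$, and split the integral according to the size of $|\psi|^2$. This gives
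\[
\sum_{a\in A}|\widehat\psi(a)|^2\le C|A|\,n^{-c}+C\int_{\{|\psi|^2>n^{1-c}\}}|\psi|^2\,d\theta.
\]
For $|A|\le n^{c/2}$, the result follows from Theorem \ref{thm:main}.
\end{proof}

\end{document}
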